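\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbf P}
\newcommand{\sH}{\mathcal H}
\newcommand{\sO}{\mathcal O}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[One-cycles and unramified $H^d$]{One-cycles and unramified $H^d$ for varieties of dimension $d$ over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $d$ over a finite field of characteristic $p$, and let $l\ne p$ be a prime. Assuming the Tate conjecture for divisors on surfaces, we show that all the higher Chow groups of one-cycles on $X$, tensored with $\Z_l$, agree with $l$-adic cohomology up to uniquely divisible groups. It follows that $H^d_\nr(X,\Q_l/\Z_l(d-1))=0$ for every $d\ge3$, and that the Kato complexes of smooth projective varieties over $\ov\F_p$ are exact in all degrees $\ge3$. For $d=3$, the vanishing is a question of Colliot-Th\'el\`ene and Kahn, and a hypothesis in their local-global theorem for zero-cycles. No conjecture of Bass or Beilinson is used.
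\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective variety of dimension $d$ over a finite field $\F$ of characteristic $p$, and let $l\neq p$ be a prime. Among its birational invariants is the unramified cohomology group
$$H^d_\nr(X,\Q_l/\Z_l(d-1)).$$
For curves it describes unramified abelian $l$-coverings, and for surfaces it is the $l$-primary Brauer group. In both cases it can be nonzero.

Colliot-Th\'el\`ene and Kahn asked whether it vanishes when $d=3$ \cite[Question 5.4; see also Remarque 5.5]{CTK}. They proved that if a threefold $X$ fibred over a curve satisfies the Tate conjecture for divisors, and if this group is divisible, then the Brauer--Manin obstruction controls zero-cycles on the generic fibre \cite[Th.~7.4]{CTK}. For general $X$, even the finiteness of the group was obtained there only from the conjectures of Tate and Beilinson together.

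The only conjecture used in the present paper is the following one.

\medskip
\noindent\textbf{\textit{Conjecture}} (T). \emph{For every smooth projective surface $S$ over a finite field of characteristic $p$, the map $\Pic(S)\otimes\Q_l\to H^2(S,\Q_l(1))$ is surjective.}
\medskip

The closest earlier results are these.
\begin{itemize}
\item The group $H^3_\nr(X,\Q_l/\Z_l(2))$ vanishes for conic bundles over surfaces if $p\ne2$ (Parimala and Suresh \cite{PS}), for fibrations in geometrically rational surfaces (Tian \cite{Ti}), and, with a few exceptions on $(p,l)$, for the cube of the Fermat cubic (Scavia and Suzuki \cite{SS}).
\item The map $CH_1(X)\otimes\Z_l\to H^{2d-2}(X,\Z_l(d-1))$ is onto for separably rationally connected fibrations over a curve (Tian and Xu \cite{TX}). Under (T), Schoen \cite{Sc1} proved the analogue over $\ov\F$ for all $X$. Still under (T), surjectivity over $\F$ holds for almost all $l$ if $p>2$ and $X$ lifts to the Witt vectors; for $d=3$ this makes $H^3_\nr$ divisible \cite[Th.~1.2]{SS}.
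\item The higher Chow groups of \emph{zero}-cycles with coefficients $\Z/l^n$ agree with \'etale cohomology (Kerz and Saito \cite{KS}).
\end{itemize}

We prove the analogue of the last result for one-cycles, in all degrees and all dimensions.

\medskip
\noindent\textbf{\textit{Theorem}} (Theorem \ref{main}). \emph{Conjecture \textup{(T)} holds if and only if, for every smooth projective variety $X$ of dimension $d$ over a finite field of characteristic $p$ and every $j\ge0$, the cycle map
$$CH_1(X,j)\otimes\Z_l\to H^{2d-2-j}(X,\Z_l(d-1))$$
is surjective with uniquely divisible kernel. In that case
$$CH_1(X,j;\Z/l^n)\to H^{2d-2-j}(X,\mu_{l^n}^{\otimes d-1})$$
is injective for $j=0$ and bijective for $j\ge1$, and
$$H^d_\nr(X,\Q_l/\Z_l(d-1))=0\quad\text{for all } d\ge3.$$}

Thus the hypothesis on $H^3_\nr$ in \cite[Th.~7.4]{CTK} is the first of a series of vanishing statements which all follow from (T). The cases $p=2$ and $l=2$ are included. The vanishing remains conditional: we need (T) for all surfaces, and not just the Tate conjecture for $X$. We prove nothing for $l=p$.

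\medskip

The paper is arranged as follows. In \S\ref{tools} we introduce the cone $K$ of the cycle map; the theorem amounts to the vanishing of its homology groups $K_t$ for $t\ge2$.

In \S\S\ref{vanishing} and \ref{surj} we treat $t=2$, which starts an induction. The method is Schoen's \cite{Sc1,Sc2}: one finds Tate classes on hyperplane sections by means of monodromy and Chebotarev's theorem. To apply it over $\F$ and at every $l$, we adapt Ebeling's arguments on vanishing lattices \cite{Eb}.

In \S\ref{rigidity} we establish a global form of Suslin's rigidity principle \cite{Su}. It provides a smooth variety over $X\times X$, along the whole diagonal, on which the two projections agree modulo $l$ as zero-cycles.

In \S\ref{higher} we use this variety to pass from $K_{t-1}=0$ to $K_t=0$. This step uses no conjecture. The idea of combining affine Lefschetz theorems with normal crossing divisors and alterations comes from the work of Jannsen, Kerz and Saito on Kato's conjecture \cite{JS,KS}.

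In \S\ref{global} we draw consequences over global fields.

\subsection*{Notation}
Varieties are quasi-projective and may be reducible. We write $\ov V=V\times_\F\ov\F$. A connected smooth projective variety is regarded over its field of constants. By transfer, we may always replace $\F$ by an extension of degree prime to $l$. We do so tacitly in order to choose \emph{general} members of linear systems.

Lower indices denote homological degrees. The truncation $\tau_{\ge2}$ keeps the homology in degrees $\ge2$, and $C/l$ is the cone of multiplication by $l$ on a complex $C$. Completion means derived $l$-adic completion. If a homology group $N$ of a complete complex satisfies $N=lN$, then $N=0$.

\section{Tools}\label{tools}

\subsection{Motivic and \'etale homology}
We use Voevodsky's effective motives with $p$ inverted \cite{MVW}, \cite[Ch.~5]{Ke}. For a smooth $\F$-variety $V$, put
$$A(V)=R\varprojlim\nolimits_n R\mathrm{Hom}(\Z(1),M(V)/l^n).$$
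Let $E(V)$ be the same complex formed with \'etale motives, and let $K(V)$ be the cone of $A(V)\to E(V)$. We choose models which are covariant functors of $V$, and write $A_t$, $E_t$, $K_t$ for their homology. Given $Y\to X$ and any such functor $F$, we write $F(X,Y)$ for the cone of $F(Y)\to F(X)$.

By the rigidity theorem of Suslin and Voevodsky \cite[Lectures 9, 10]{MVW}, $E(V)=R\Gamma(\F,C(\ov V)(-1))$, where $C(\ov V)$ is the $\Z_l$-dual of $R\Gamma(\ov V,\Z_l)$. We take this formula as the definition of $E(V)$ when $V$ is singular.

For projective $Z$, possibly singular, $\mathrm{Hom}(\Z(1)[t],M(Z))$ is the group $CH_1(Z,t-2)[1/p]$, and $M$ satisfies descent for finite closed coverings \cite[Ch.~5]{Ke}. If $X$ is smooth and projective of dimension $d$, then $A_t(X)=0$ for $t\le1$ and $E_t(X)=H^{2d-t}(X,\Z_l(d-1))$. Hence
\begin{equation}\label{K2}
K_2(X)=\mathrm{Coker}\bigl(CH_1(X)\otimes\Z_l\to H^{2d-2}(X,\Z_l(d-1))\bigr).
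\end{equation}

Let $\epsilon$ be the projection from the \'etale to the Zariski site. By the theorem of Rost and Voevodsky \cite{Vo}, the motivic complex $\Z/l^n(i)$ is the part of $R\epsilon_*\mu_{l^n}^{\otimes i}$ in cohomological degrees $\le i$. The sheaves $\sH^q=R^q\epsilon_*\mu_{l^n}^{\otimes d-1}$ on $X$ vanish for $q>d+1$. We obtain exact sequences
\begin{equation}\label{BO}
\begin{aligned}
H^{d-t-2}(X,\sH^{d+1})&\to H^{d-t}(X,\sH^d)\\
&\to H_t(K(X)/l^n)\to H^{d-t-1}(X,\sH^{d+1}).
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{top}
K_t(X)=0\quad\text{for } t>\dim X.
\end{equation}

\subsection{Birational invariance}
We shall use two further theorems. Kerz and Saito \cite[Th.~0.4]{KS} proved that $H^i(X,\sH^{d+1}(\mu_l^{\otimes d}))=0$ for $i<d$, with $X$ as above. Gabber \cite[Exp.~X, Th.~2.1]{ILO} proved that an integral projective $\F$-variety has a smooth projective alteration of degree prime to $l$, on which a given proper closed subset becomes a strict normal crossing divisor.

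\begin{lem}\label{bir}
Let $V$ be smooth and let $t\ge2$.
\begin{itemize}
\item[(a)] If $V'\subset V$ is a dense open subset, then $K_t(V')\simeq K_t(V)$.
\item[(b)] The group $K_t(V)$ is a direct summand of $K_t(X)$ for some smooth projective $X$.
\item[(c)] Let $f,g:V\to X$ be morphisms to a smooth projective variety. If $f(\eta)-g(\eta)\in l\,CH_0(X_{\F(\eta)})$ at each generic point $\eta$ of $V$, then $f_*-g_*$ maps $K_t(V)$ into $lK_t(X)$.
\end{itemize}
\end{lem}

\begin{proof}
Define $K^c(V)$ like $K(V)$, using $M(V)(c)[2c]$ in place of $M(V)$. Suppose first that $V$ is projective of dimension $d$. The argument giving \eqref{BO} shows that $K^c(V)=0$ for $c\ge2$, and that $H_t(K^1(V)/l)=H^{d+1-t}(V,\sH^{d+1}(\mu_l^{\otimes d}))$. So $K^1(V)$ is concentrated in degree $1$.

Now let $V$ be any smooth connected variety. By the Gysin triangles, the cone of $K^c(V')\to K^c(V)$ is an iterated extension of complexes $K^{c'}(S)$, with $c'>c$ and $S$ smooth of smaller dimension. By Gabber's theorem, some $V'$ has a finite covering $V''$ of degree prime to $l$ which is open in a smooth projective variety, and $K^c(V')$ is a summand of $K^c(V'')$. Induction on the dimension gives $K^c(V)=0$ for $c\ge2$. It follows that $K^1$ is a birational invariant and is concentrated in degree $1$. This yields (a) and (b).

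In (c), the difference $f-g$ is divisible by $l$ in $\mathrm{Hom}(M(V'),M(X))$ for small $V'$, since the limit of these groups is $CH_0(X_{\F(\eta)})[1/p]$. Apply (a).
\end{proof}

\subsection{A Lefschetz theorem}

\begin{lem}\label{lef}
Let $X$ be smooth, projective and geometrically connected of dimension $d$. Let $Z$ be a variety, $Y\to X\times Z$ a smooth morphism, and $f:Y\to X$ its first component. Let $X_0$ be a general hyperplane section and $Y_0=f^{-1}(X_0)$.
\begin{itemize}
\item[(a)] One has $E_t(Y,Y_0)=0$ for $t\le d-2$.
\item[(b)] If $f$ is surjective with geometrically connected generic fibre, the cone of $E(X_0,Y_0)\to E(X,Y)$ has no homology in degrees $\le d$.
\end{itemize}
\end{lem}

\begin{proof}
As $\F$ has cohomological dimension $1$, it suffices to prove the same statements over $\ov\F$, with coefficients $\Lambda=\Z/l$ and with both bounds raised by one.

The universal hyperplane section is smooth over $X$. Smooth base change, followed by generic base change over the dual projective space \cite[Th.~finitude, 1.9]{SGA45}, shows that the formation of $Rf_*\Lambda$ commutes with restriction to $X_0$. Thus $H^*(Y,Y_0)=H^*_c(U,Rf_*\Lambda)$, where $U=X\setminus X_0$. By duality,
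$$H_t(Y,Y_0)=H^{2d-t}(U,\mathcal F),\qquad \mathcal F=Rf_!\,\omega_Y[-2d],$$
where $\omega_Y$ is the dualizing complex. Since $Y$ is smooth over $X\times Z$, the stalk of $\mathcal F$ at $x$ in degree $-i$ is $H_i(Y_x,\Lambda)$. So $\mathcal F$ lies in degrees $\le0$, and Artin's vanishing theorem on the affine variety $U$ gives (a).

In case (b), the cone $\mathcal P$ of $\mathcal F\to\Lambda$ lies in degrees $\le-1$, and its cohomology sheaf in degree $-1$ has support of dimension $<d$. Artin's theorem gives $H^{2d-t}(U,\mathcal P)=0$ for $t\le d+1$.
\end{proof}

\section{Vanishing cycles}\label{vanishing}

\subsection{Groups generated by reflections}
Let $M$ be a finitely generated $\Z_l$-module with a symmetric bilinear form, possibly degenerate. If $(\theta,\theta)=2$, put $s_\theta(x)=x-(x,\theta)\theta$. An \emph{$\mathsf E_{10}$-configuration} is a family of ten elements whose Gram matrix is the Cartan matrix of the tree $\mathsf E_{10}=T_{2,3,7}$. The next statement is a variant of results of Eichler and Ebeling \cite{Eb}.

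\begin{prop}\label{eichler}
Let $\Gamma$ be a closed group of isometries of $M$, topologically generated by the reflections $s_\theta$ for $\theta$ in a single $\Gamma$-orbit $\Delta$. Let $N$ be the span of $\Delta$. Suppose that $\Delta$ contains an $\mathsf E_{10}$-configuration. If
$$x'-x\in N,\qquad (x,x)=(x',x'),\qquad (x,N)=(x',N)=\Z_l,$$
then $x'\in\Gamma x$.
\end{prop}

\begin{proof}
The configuration spans a unimodular module $U\perp L$. Here $L=\mathsf E_8\otimes\Z_l$, and $U$ has an isotropic basis $e,f$ with $(e,f)=1$. We number it so that $\theta_1,\dots,\theta_8$ are the simple roots of $L$, $\theta_9=e-\alpha_0$ with $\alpha_0$ the highest root, and $\theta_{10}=-e-f$. Write $N=U\perp N_1$, and fix a primitive isotropic vector $\mu\in L$.

The form on $N$ is even. For $\lambda\in N\cap e^\perp$, put
$$t(e,\lambda)x=x+(x,e)\lambda-(x,\lambda)e-\tfrac12(\lambda,\lambda)(x,e)e.$$
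This isometry is additive in $\lambda$ and depends only on $\lambda$ modulo $e$. If $(\theta,\theta)=2$ and $(\theta,e)=0$, then $t(e,\theta)=s_\theta s_{\theta+e}$. For each root $\alpha$ of $\mathsf E_8$, both $\alpha$ and $\alpha+e$ lie in $\Delta$. So the submodule
$$N'=\{\lambda\in N_1:\ t(e,\lambda)\in\Gamma\}$$
contains $L$. Conjugating by $s_{\theta_{10}}$, we also get $t(f,\lambda)\in\Gamma$ for $\lambda\in N'$.

Suppose that $(x,U+N')=\Z_l$. We claim that $\Gamma$ moves $x$, within $x+U+N'$, to an element with $(x,\mu)=1$ and with prescribed values of $(x,e)$ and $(x,f)$. If neither of these two values is a unit, a suitable $t(f,\lambda)$ makes $(x,e)$ a unit. Once one of them is a unit, the $t(e,\lambda)$ or the $t(f,\lambda)$ with $\lambda\in L$ change the $L$-component of $x$ at will, so we can arrange $(x,\mu)=1$. Then $t(f,c\mu)$ subtracts $c$ from $(x,e)$ and preserves $(x,f)$ and $(x,\mu)$. The same holds with $e$ and $f$ exchanged. This proves the claim.

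Let $\theta\in\Delta$ satisfy $(\theta,U+N')=\Z_l$. Move it so that $(\theta,\mu)=1$ and $(\theta,e)=0$. Then $\theta+e=t(e,-\mu)\theta$ lies in $\Delta$. Hence $t(e,\theta)\in\Gamma$, and $\theta\in U+N'$. It follows that every $s_\theta$ with $\theta\in\Delta$ preserves $U+N'+lN$. This module contains $\theta_1$, so it contains $\Delta$. By Nakayama's lemma, $N'=N_1$.

Finally, move $x$ and $x'$ so that $(x,e)=(x',e)=1$. After applying some $t(e,\lambda)$ to $x$, we have $x'-x=ce$. Comparing squares gives $c=0$.
\end{proof}

\subsection{Hyperplane sections of a threefold}\label{PL}
Let $X$ be a smooth connected projective threefold over $\ov\F$, embedded by a power $\mathcal L$, of exponent at least $2$, of a very ample bundle. Let $P=|\mathcal L|$, let $D\subset P$ be the discriminant, an irreducible hypersurface, and let $B=P\setminus D$. For a smooth surface $S$, we give $H^2(S,\Z_l(1))$ the \emph{negative} of the intersection form.

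We recall the following from \cite[Exp.~XV, XVII]{SGA7} and \cite[\S4]{De}; it holds in all characteristics. When $S$ degenerates over a trait to a surface $S_0$ with one node (ordinary double point), the cone of $R\Gamma(S_0,\Z_l(1))\to R\Gamma(S,\Z_l(1))$ is $\Z_l[-2]$. The resulting map $H^2(S,\Z_l(1))\to\Z_l$ is $(\,\cdot\,,\delta)$, where $(\delta,\delta)=2$. Inertia acts through $\{1,s_\delta\}$. The geometric generic line $\ell\subset P$ is a Lefschetz pencil. At its critical points inertia acts nontrivially, by the local invariant cycle theorem \cite[3.6.1]{De}.

By Bertini's theorem, $\pi_1(\ell\cap B)\to\pi_1(B)$ is onto. So $\pi_1(B)$ is topologically generated by the conjugates of these inertia groups. They are all conjugate in $\pi_1(B)$, because the points of $\ell\cap D$ are conjugate over the field of definition of $\ell$. We call the elements of the orbit of $\delta$ the \emph{vanishing cycles}.

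\begin{lem}\label{node}
Let $R$ be a strictly henselian noetherian local domain in which $l$ is invertible. Consider a flat projective family of surfaces over $R$, with smooth generic fibre, whose special fibre has one node as its only singularity. Then the Galois group of the fraction field of $R$ acts on $H^2(S,\Q_l(1))$ through a group $\{1,s_\delta\}$.
\end{lem}

\begin{proof}
It acts by isometries fixing the image of $H^2(S_0)$. On pulling back to a trait dominating $R$, one sees that this image is $\delta^\perp$.
\end{proof}

At a one-nodal point of $P$, this local group contains an inertia group of $D$. The element $\delta$ is then a vanishing cycle.

\begin{prop}\label{E10}
If $\mathcal L$ is a sufficiently high power, the vanishing cycles contain an $\mathsf E_{10}$-configuration.
\end{prop}

\begin{proof}
\emph{Step 1: quartics in $\P^3$.} Over $\mathbb C$, the vanishing cycles of quartics are all the vectors of square $2$ in the primitive lattice \cite{Be,Eb}. This lattice contains $\mathsf E_{10}$. We transfer the conclusion to characteristic $p$.

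Lift the geometric generic pencil to a line $\ell_W$ over the Witt vectors. Let $\tilde\ell$ be the normalization of $\ell_W$ in the connected Galois covering defined by $H^2(S,\Z/l^n(1))$, for $n$ large. Its special fibre is connected, and is smooth away from the critical points. Let $\tilde s$ lie over a critical point of the special fibre. The stabilizer of $\tilde s$ permutes transitively the branches of the special fibre at $\tilde s$, and has order at most $2$ by Lemma \ref{node}. The stabilizer of one branch is the inertia group in characteristic $p$, which is nontrivial. So there is only one branch, and the special fibre is irreducible.

The monodromy group in characteristic $p$ therefore contains the complex one. By Lemma \ref{node} again, a local reflection in characteristic $p$ is also one in characteristic $0$. Hence every complex vanishing cycle is a vanishing cycle in characteristic $p$. Choose an $\mathsf E_{10}$-configuration $\alpha_1,\dots,\alpha_{10}$ among them.

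\emph{Step 2: the quartic cone.} Let $\mathbf A$ be the affine space of polynomials $g(y_1,y_2,y_3)$ of degree $\le4$ over $\ov\F$. Let $R$ be its strict henselization at the generic point of the subspace of homogeneous quartics. Let $G_R$ be the Galois group of the fraction field of $R$, and $Q\to\Spec R$ the family of projective quartics.

The action $g\mapsto u^4g(y/u)$ of $\mathbf G_m$ lifts to the universal family. It therefore lifts to the normalization of $\mathbf A$ in the connected covering defined by $H^2(S,\Z/l^n(1))$. The ring of this normalization is a nonnegatively graded domain. Its ideal of elements of positive degree is thus the only prime over our point, whose decomposition group consequently maps onto the monodromy group. This decomposition group normalizes $G_R$, and the discriminant passes through the point. So each $s_{\alpha_i}$ is induced by an element $\rho_i\in G_R$ lying in the inertia group of a branch of the discriminant.

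\emph{Step 3: passage to $X$.} Choose $x\in X(\ov\F)$, \'etale coordinates $y_1,y_2,y_3$ at $x$, and a local trivialization of $\mathcal L$. Let $\sO$ be the henselization of $X_R$ at the point $x$ of the special fibre. Let $g\in\sO$ be the universal polynomial and $I=(g,\partial_1g,\partial_2g,\partial_3g)$. The cone has an isolated singularity, so $\sO/I^3$ is finite over $R$. If $\mathcal L$ is a high power, Bertini's theorem and Nakayama's lemma provide $h\in H^0(X,\mathcal L)\otimes R$, congruent to $g$ modulo $I^3$, whose special fibre is smooth outside $x$. By Tougeron's lemma \cite[Lemma 5.11]{Ar}, we have $h=u\,g(y+\xi)$ with $u-1,\xi_i\in I^2$. So the family $S\to\Spec R$ defined by $h$ and the family $Q$ have isomorphic henselizations at the singular points of their special fibres. By properness, their fibres have the same singularities.

By proper base change and the local acyclicity of smooth morphisms, the cone of $R\Gamma(S_0)\to R\Gamma(S_{\bar\eta})$, with its $G_R$-action, depends only on this henselization. The group $G_R$ acts trivially on $H^*(S_0)$ and on $H^i(S_{\bar\eta},\Q_l)$ for $i\ne2$. Hence for every $\rho\in G_R$, the traces of $\rho-1$ on $H^2(S_{\bar\eta},\Q_l(1))$ and on $H^2(Q_{\bar\eta},\Q_l(1))$ are equal.

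By Lemma \ref{node} and the remark after it, $\rho_i$ acts on the first space either trivially or as the reflection in a vanishing cycle $\delta_i$. The trace excludes the first case. Taking $\rho=\rho_i\rho_j$ gives $(\delta_i,\delta_j)^2-4=(\alpha_i,\alpha_j)^2-4$. As the diagram is a tree, the $\delta_i$ form an $\mathsf E_{10}$-configuration after changes of sign.
\end{proof}

\section{Surjectivity of the cycle map}\label{surj}

\begin{prop}\label{base}
Under \textup{(T)}, one has $K_2(V)=0$ for every smooth variety $V$ over a finite field of characteristic $p$.
\end{prop}

By Lemma \ref{bir}(b) and \eqref{K2}, we must show that the cycle map is onto for smooth projective $X$. This is clear for curves. For surfaces it follows from (T) and the Kummer sequence \cite[Remarque 3.16]{CTK}. Lemma \ref{lef}(a), with $Y=X$, reduces higher dimensions to dimension $3$. So let $X$ be a threefold and $w\in H^4(X,\Z_l(2))$. Choose $\mathcal L$ over $\F$ as in Proposition \ref{E10}, and regard $P$ and $B$ as $\F$-varieties.

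\subsection{The local system attached to $w$}
Let $\pi:\mathcal S\to P$ be the universal surface. Let $\mathcal A$ be the pull-back to $P$ of the complex $R\Gamma(\ov X,\Z_l(2))[4]$ on $\Spec\F$. The Gysin map $i_*$ and the class $w$ define exact triangles
$$\mathcal N\to R\pi_*\Z_l(1)[2]\xrightarrow{i_*}\mathcal A,\qquad
\mathcal M\to R\pi_*\Z_l(1)[2]\oplus\Z_l\xrightarrow{(i_*,-w)}\mathcal A.$$
Let $N$ and $M$ be the stalks of $\mathcal N$ and $\mathcal M$ in degree $0$ at a geometric point of $B$, corresponding to a surface $S$. Since $\ov X\setminus S$ is affine, there is an exact sequence of $\pi_1(B)$-modules
$$0\to N=H^3(\ov X\setminus S,\Z_l(2))\to M\xrightarrow{\deg}\Z_l\to0.$$
We pull back the form of $H^2(S,\Z_l(1))$ to $M$.

Suppose that the Frobenius of a closed point $b\in B$, of degree prime to $l$, fixes an element of $M$ of degree $1$. This element lifts to $H^0(b,\mathcal M)$. It gives a class in $H^2(S_b,\Z_l(1))$ whose Gysin image is $w_{\F(b)}$. That class is algebraic by (T), and then so is $w$, by transfer. It remains to find $b$.

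\begin{lem}\label{thimble}
The image $\Gamma$ of $\pi_1(\ov B)$ in $\mathrm{Aut}(M)$ satisfies the hypotheses of Proposition \ref{eichler}, with an orbit $\Delta$ spanning $N$.
\end{lem}

\begin{proof}
Let $I$ be an inertia group of the generic pencil $\ell$, with vanishing cycle $\delta$. Let $I_0\subset I$ be the subgroup of index $2$ acting trivially on $H^2(S,\Z_l(1))$. The complexes $\mathcal M$, $\mathcal N$ and $R\pi_*\Z_l(1)[2]$ have the same vanishing cycles. So $I$ acts trivially on the kernel of $(\,\cdot\,,\delta):M\to\Z_l$. By Proposition \ref{E10}, some vanishing cycle pairs to $1$ with $\delta$, so this map is already onto on $N$. We can thus write $\sigma x=x-(x,\delta)v_\sigma$ for $\sigma\in I$, with $v_\sigma\in N$.

If $\sigma\notin I_0$, then $v_\sigma$ lifts $\delta$, and $\sigma$ acts as the reflection $s_{v_\sigma}$. On $I_0$, the map $\sigma\mapsto v_\sigma$ is a homomorphism. The maximal pro-$l$ quotient of $I_0$ is generated by $\rho^2$ for a suitable $\rho\notin I_0$, so this homomorphism is zero. Hence $I$ acts through a single reflection $s_\theta$, with $\theta$ lifting $\delta$. Take $\Delta=\Gamma\theta$. By \S\ref{PL}, it only remains to show that $\Delta$ spans $N$.

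Since $(N,\delta)=\Z_l$, the complex $\mathcal N/l$ lies in degrees $\le0$ at every point of $\ell$, including the critical ones. Thus $H^2(\ell,\mathcal N/l)$ is the module of coinvariants $(N/l)_\Gamma$. By the Gysin sequence it is also $H^5((X\times\ell)\setminus\mathcal S_\ell,\Z/l)$. This last variety is an $\mathbf A^1$-bundle over the complement of the base curve in $X$. That complement is a union of two affine threefolds, so it has no $H^5$. Therefore $(N/l)_\Gamma=0$, and $\Delta$ spans $N$.
\end{proof}

\subsection{The choice of a Frobenius element}
Let $W\subset H^2(S,\Q_l(1))$ be the span of the vanishing cycles. By the hard Lefschetz theorem it is an orthogonal direct summand \cite[\S4.3]{De}. With the notation of Proposition \ref{eichler}, choose $m_1\in M$ of degree $1$ orthogonal to $U\perp L$. Put $m=m_1+f+ce$, with $c\in\Z_l$ such that the projection $v$ of $m$ to $W$ satisfies $(v,v)\ne0$. Then $(m,N)=\Z_l$.

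Let $\gamma\in\pi_1(B)$ lift the Frobenius of $\F$. Proposition \ref{eichler} applies to $m$ and $\gamma m$, so we may choose $\gamma$ with $\gamma m=m$. The same proposition shows that every $\theta\in N\cap m^\perp$ which has square $2$ and is close to $\theta_1$ belongs to $\Delta$. These $\theta$ are Zariski dense in the quadric of vectors of square $2$ in $W'=v^\perp\subset W$. So the stabilizer of $m$ in $\Gamma$ is Zariski dense in $\mathrm O(W')$. We may therefore also assume that $1$ is not an eigenvalue of $\gamma$ on $W'$.

An orthogonal transformation $g$ without eigenvalue $1$ satisfies $\det(-g)=1$. Hence $\det(-\gamma\mid W)=-1$. The same holds for all $\gamma'$ near $\gamma$, and $1$ is then a simple eigenvalue of $\gamma'$ on $W$. The kernel of the equivariant surjection $M\otimes\Q_l\to W\oplus\Q_l$ is a quotient of $H^3(\ov X,\Q_l(2))$. By the Weil conjectures, $\gamma$ has no eigenvalue $1$ on it, and neither does $\gamma'$.

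So $1$ is a semisimple eigenvalue of $\gamma'$ on $M\otimes\Q_l$, of constant multiplicity $2$, and the projector onto the fixed space is continuous in $\gamma'$. Choose $r\ge1$ such that $l^rM$ is torsion-free. For $\gamma'$ close enough to $\gamma$, projecting $m$ gives an element $m'\in m+l^rM$ of degree $1$, such that $\gamma'm'-m'$ is a torsion element of $l^rM$. Then $\gamma'm'=m'$. By Chebotarev's theorem we may take for $\gamma'$ the Frobenius of a closed point of degree congruent to $1$ modulo $l$. This proves Proposition \ref{base}.\qed

\section{Rigidity along the diagonal}\label{rigidity}

In this section $X$ is smooth, projective and geometrically connected of dimension $d\ge3$, and $c\ge2$ is an integer.

\begin{prop}\label{rig}
There are smooth morphisms $(f,g):Y\to X\times X$ and $\pi:V\to X$, and a morphism $\sigma:V\to Y$ with $f\sigma=g\sigma=\pi$, such that:
\begin{itemize}
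\item[(a)] for every point $y\in Y$, one has $f(y)-g(y)\in l\,CH_0(X_{\F(y)})$;
\item[(b)] the generic fibre of $f$ is geometrically irreducible;
\item[(c)] $V$ is open in an affine-space bundle $V^+$ over a fibre power of $\P(T_X)\to X$, and $V^+\setminus V$ has codimension $\ge c$ in every fibre over $X$.
\end{itemize}
\end{prop}

\begin{proof}
Embed $X$ by the $c$-th power of a very ample bundle. Let $B$ now denote the variety of linear subspaces $b$ of codimension $d-1$ such that $C_b=X\cap b$ has dimension $1$. The universal curve $\mathcal C\to B$ is flat and projective. Let $V_1\subset\mathcal C$ be the locus where it is smooth.

The pairs $(x,b)$ such that $b$ meets $X$ transversally at $x$ form an affine-space bundle $V_1^+$ over $\P(T_X)$, and $V_1$ is open in $V_1^+$. To contain a given subvariety of positive dimension imposes at least $c$ conditions on hyperplanes through $x$. Cutting by one hyperplane at a time, we see that $V_1^+\setminus V_1$ has codimension $\ge c$ in each fibre over $X$.

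Put $\mathcal D=V_1\times_BV_1=\{(x,x',b)\}$. It is smooth and irreducible, and both projections to $X$ are smooth. Over the open set $\mathcal D^\circ$ where $C_b$ is smooth, the $l$-th roots of $\sO(x-x')$ in the Jacobian of $C_b$ form a finite \'etale covering. The trivial root is a section of it over the diagonal. Let $\tilde{\mathcal D}$ be the normalization of $\mathcal D$ in the component containing this section. Since $V_1$ is normal, the section extends to a morphism $V_1\to\tilde{\mathcal D}$.

We claim that $\tilde{\mathcal D}\to\mathcal D$ is \'etale along this whole section. Let $R$ be the strict henselization of $\mathcal D$ at a point of the diagonal, and let $J\subset R$ be the ideal of the diagonal. By proper base change, $H^i(\mathcal C_R,\mu_l)=H^i(\mathcal C_{R/J},\mu_l)$. Taking $i=2$ shows that $\sO(x-x')$ has an $l$-th root on $\mathcal C_R$. Taking $i=1$ shows that we can choose this root to be trivial on $\mathcal C_{R/J}$. It defines a section of $\tilde{\mathcal D}$ over $\Spec R\times_{\mathcal D}\mathcal D^\circ$, which extends to $\Spec R$ and agrees with the given section on the diagonal. As $\tilde{\mathcal D}$ is normal, the claim follows.

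Let $G\subset\tilde{\mathcal D}$ be the \'etale locus. The zero-cycle $x-x'$ on $X$ is divisible by $l$ at the generic point of $G$. By specialization, it is so at every point of $G$.

Put $r=d+c-1$. The $r$-fold product $G\times_X\dots\times_XG$ is \'etale over the smooth variety of chains $(x_0,b_1,x_1,\dots,b_r,x_r)$. Put $f=x_0$ and $g=x_r$; then (a) holds. The sections define a map $\sigma$ on the $r$-th fibre power of $V_1$ over $X$. Let $V$ be the open subset of this fibre power on which the tangent directions $\tau_1,\dots,\tau_r$ of the curves span $T_xX$. It satisfies (c).

At a point of $\sigma(V)$, the image of the differential of $(f,g)$ contains the diagonal. It also contains $(0,\tau_i)$, as one sees by moving $x_i=\dots=x_r$ along $C_{b_i}$. So $(f,g)$ is smooth there. Let $Y$ be the connected component of the smooth locus of $(f,g)$ containing $\sigma(V)$. The generic fibre of $f$ is smooth and connected, and it receives a map from the geometrically connected generic fibre of $\pi$. This gives (b).
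\end{proof}

For a morphism $T\to X$, put $V_T=V\times_XT$ and $Y_T=Y\times_{g,X}T$. We always map $Y_T$ to $X$ by $f$. The morphism $Y_T\to X\times T$ is smooth, and $\sigma$ induces an $X$-morphism $V_T\to Y_T$.

\begin{cor}\label{rigcor}
Let $T$ be smooth and projective.
\begin{itemize}
\item[(a)] If $t\ge2$ and $K_t(T)=0$, then $f_*K_t(Y_T)\subset lK_t(X)$.
\item[(b)] One has $A_t(V_T^+,V_T)=0$ for $t\le c$. In particular $A_t(V_T)=0$ for $t\le1$, and $A_t(V_T)\to A_t(T)$ is onto for $t\le c$.
\item[(c)] Suppose that $T$ maps birationally onto a general hypersurface section of large degree, possibly required to contain a given curve. Then $f:Y_T\to X$ is surjective, with geometrically irreducible generic fibre.
\end{itemize}
\end{cor}

\begin{proof}
Part (a) follows from Lemma \ref{bir}(c), since $g$ factors through $T$ on $Y_T$.

For (b), the cone of $M(V_T)\to M(V_T^+)$ is an iterated extension of motives $M(S)(i)[2i]$ with $i\ge c$. By cancellation,
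$$\mathrm{Hom}(\Z(1)[t],M(S)(i)[2i])=\mathrm{Hom}(\Z,M(S)(i-1)[2i-t]).$$
This is zero for $t\le i$, because $M(S)(i-1)$ is a complex of Nisnevich sheaves in degrees $\le i-1$. The other assertions follow from homotopy invariance and the projective bundle formula.

For (c), the image of $Y$ in $X\times X$ is open and contains the diagonal. Let $\Sigma$ be its complement. The fibres $\Sigma_x\subsetneq X$ have bounded degree, so none contains a geometrically integral hypersurface of large degree. This gives surjectivity. The geometric generic fibre of $Y\to X$ is irreducible, and $g$ is smooth on it. Bertini's irreducibility theorem \cite[Th.~6.3]{Jo} applies away from the base locus of the linear system. By smoothness, every component of the geometric generic fibre of $Y_T\to X$ dominates $T$, so there is no other component.
\end{proof}

\section{Higher one-cycles and unramified $H^d$}\label{higher}

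\subsection{Statement of the theorem}

\begin{theo}\label{main}
Let $l\ne p$. The following are equivalent, where $X$ runs through the smooth projective varieties over finite fields of characteristic $p$, and $d=\dim X$.
\begin{itemize}
\item[(i)] Conjecture \textup{(T)} holds.
\item[(ii)] One has $K_t(X)=0$ for all $X$ and all $t\ge2$.
\item[(iii)] For all $X$ and all $j\ge0$, the map
$$CH_1(X,j)\otimes\Z_l\to H^{2d-2-j}(X,\Z_l(d-1))$$
is surjective with uniquely divisible kernel.
\end{itemize}
They imply the following, for all $X$ and $n$.
\begin{itemize}
\item[(a)] The map $CH_1(X,j;\Z/l^n)\to H^{2d-2-j}(X,\mu_{l^n}^{\otimes d-1})$ is injective for $j=0$ and bijective for $j\ge1$.
\item[(b)] If $d\ge3$, then $H^d_\nr(X,\mu_{l^n}^{\otimes d-1})=0$ and $H^d_\nr(X,\Q_l/\Z_l(d-1))=0$.
\item[(c)] For $t\ge3$, the groups $H^{d-t}(X,\sH^d(\mu_l^{\otimes d-1}))$ and $H^{d-t}(\ov X,\sH^d(\Z/l^n))$ vanish.
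\end{itemize}
\end{theo}

By the Gersten resolution, the second group in (c) is the homology in degree $t$ of the Kato complex of $\ov X$. The term of degree $t$ of this complex is the sum of the groups $H^t(\ov\F(x),\Z/l^n)$ over the points $x$ of dimension $t$.

\subsection{The inductive step}

\begin{theo}\label{step}
Let $a\ge3$. Suppose that $K_t=0$ for $2\le t<a$ on all smooth projective varieties over finite fields of characteristic $p$. Then $K_a=0$ on these varieties.
\end{theo}

\begin{proof}
By Lemma \ref{bir}(b), the hypothesis extends to all smooth varieties. We use induction on $d=\dim X$. By \eqref{top} we may assume $d\ge a$. Let $x\in K_a(X)$. It suffices to prove that $x\in lK_a(X)$. We write $\partial:K_a\to A_{a-1}$ for the boundary map, and we shall apply \S\ref{rigidity} with $c=a$.

\medskip\noindent\emph{First case: $d=a=3$.}
The map $CH_1(X)\otimes\Z_l\to E_2(X)$ is onto, and its target is finitely generated. So the kernel of $A_2(X)\to E_2(X)$ is the completion of its kernel. After changing $x$ by an element of $lK_3(X)$, we may therefore assume that $\partial x$ is the class of a one-cycle $z$ with coefficients in $\Z_l$.

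Let $T$ be a resolution of a general surface section of large degree containing the support of $z$. That section is generically smooth along the support, so $z$ comes from $A_2(T)$. By Corollary \ref{rigcor}(b) it comes from $A_2(V_T)$, and hence, through $\sigma$, from $A_2(Y_T)$.

The image $o$ of $x$ in $K_3(X,Y_T)$ thus satisfies $\partial o=0$, and comes from $E_3(X,Y_T)$. Let $X_0$ be a general hyperplane section, and let $Y_{T,0}$ be its inverse image in $Y_T$. By Corollary \ref{rigcor}(c) and Lemma \ref{lef}(b), the map $E_3(X_0,Y_{T,0})\to E_3(X,Y_T)$ is onto. So $o$ comes from $K_3(X_0,Y_{T,0})$. This group lies between $K_3(X_0)=0$ and $K_2(Y_{T,0})=0$. Therefore $o=0$ and $x\in f_*K_3(Y_T)$. Since $K_3(T)=0$, Corollary \ref{rigcor}(a) concludes.

\medskip\noindent\emph{Second case: $d\ge4$.}
In general $\partial x$ is only known to be supported on a singular divisor. The groups $K_t$ with $t\le1$ attached to its strata would interfere with the argument above, so we truncate. For smooth varieties put
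$$\bar A=(\tau_{\ge2}A)/l,\qquad \bar E=(\tau_{\ge2}E)/l,\qquad \bar K=\mathrm{Cone}(\bar A\to\bar E).$$
Since $K_2=0$, we have $\bar K=(\tau_{\ge3}K)/l$. So, on all smooth varieties,
\begin{equation}\label{conn}
\bar K_t=0\ \text{ for } t<a,\qquad \bar K_a=K_a/l.
\end{equation}
We regard $x$ as an element of $\bar K_a(X)$ and prove that it is zero.

\emph{Choice of a divisor.} The class $\partial x\in\bar A_{a-1}(X)=CH_1(X,a-3;\Z/l)$ is supported in dimension $a-2<d$. Thus it vanishes outside some divisor $Z$. By Gabber's theorem and transfer, we may replace $X$ by an alteration and assume that $Z=\bigcup Z_i$ has strict normal crossings. Now construct $Y$ and $V$. Then add to $Z$ one more component $Z_*$, a general hypersurface section of large degree.

The morphism $f:Y_Z\to X$ is surjective and has geometrically connected generic fibre. Indeed, this holds for $Y_{Z_*}$ by Corollary \ref{rigcor}(c). Any other component of the geometric generic fibre dominates a geometric component of some $Z_i$, so it meets the inverse image of the general hypersurface $Z_*$.

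For nonempty $I$, put $Z_I=\bigcap_{i\in I}Z_i$. The smooth varieties $Z_I$, $V_{Z_I}$, $V^+_{Z_I}$ and $Y_{Z_I}$ form diagrams $Z_\bullet$, $V_\bullet$, $V^+_\bullet$ and $Y_\bullet$. We extend our functors to such diagrams by taking total complexes, with the term indexed by $I$ shifted up by $|I|-1$. By \eqref{conn}, $\bar K_t$ vanishes on such a diagram for $t<a$, and $\bar K_a$ is generated by the terms with $|I|=1$. Descent for closed coverings gives $E(Y_\bullet)=E(Y_Z)$ and $\bar A_{a-1}(Z_\bullet)=CH_1(Z,a-3;\Z/l)$.

\emph{Lifting $\partial x$.} By localization, $\partial x$ comes from $\bar A_{a-1}(Z_\bullet)$. By Corollary \ref{rigcor}(b), the truncation has no effect on $A(V_{Z_I})$. Nor does it affect $A(V^+_{Z_I})$ or $A(Z_I)$. The same corollary and the projective bundle formula now show that both maps
$$\bar A_{a-1}(V_\bullet)\to\bar A_{a-1}(V^+_\bullet)\to\bar A_{a-1}(Z_\bullet)$$
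are onto. Applying $\sigma$, we find that $\partial x$ comes from $\bar A_{a-1}(Y_\bullet)$. So the image $o$ of $x$ in $\bar K_a(X,Y_\bullet)$ comes from $\bar E_a(X,Y_\bullet)$.

\emph{Lifting $x$.} Let $X_0$ be a general hyperplane section, and let $Y_{\bullet,0}$ be the diagram of its inverse images, which are smooth. Since $d\ge4$, Lemma \ref{lef}(a) shows that the inclusions $X_0\subset X$ and $Y_{Z_I,0}\subset Y_{Z_I}$ induce isomorphisms on $E_t$ for $t\le1$. Hence the cone of
$$\bar E(X_0,Y_{\bullet,0})\to\bar E(X,Y_\bullet)$$
is the reduction modulo $l$ of the cone of $E(X_0,Y_{Z,0})\to E(X,Y_Z)$. By Lemma \ref{lef}(b), it has no homology in degree $a\le d$. So $o$ comes from $\bar K_a(X_0,Y_{\bullet,0})$. This group lies between $\bar K_a(X_0)$, which is zero by induction on $d$, and $\bar K_{a-1}(Y_{\bullet,0})=0$. Therefore $o=0$.

It follows that $x$ comes from $\bar K_a(Y_\bullet)$, and hence from $\bigoplus_iK_a(Y_{Z_i})/l$. By induction on $d$ we have $K_a(Z_i)=0$. Corollary \ref{rigcor}(a) gives $x=0$ in $K_a(X)/l$.
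\end{proof}

\subsection{Proof of Theorem \ref{main}}
Proposition \ref{base} and Theorem \ref{step} show that (i) implies (ii). Taking $d=2$ and $j=0$ shows that (iii) implies (i).

Assume (ii). Then $A_t(X)\simeq E_t(X)$ for $t\ge2$. Put $N_j=CH_1(X,j)\otimes\Z_l$. The Tate module of $N_j$ is torsion-free. It is a quotient of $A_{j+3}(X)\simeq E_{j+3}(X)$, which is finite by the Weil conjectures. So all these Tate modules vanish, and the derived completion of $N_j$ is $E_{j+2}(X)$. The map $N_j\to E_{j+2}(X)$ thus has uniquely divisible kernel and cokernel. The cokernel is finitely generated over $\Z_l$, so it is zero. This proves (iii).

By (ii), we also have $H_t(K(X)/l^n)=0$ for $t\ge3$, which is (a). The sequence \eqref{BO} with $t=d$ gives (b). For $n=1$ we may assume $\mu_l\subset\F$, and then the first term of \eqref{BO} vanishes by the theorem of Kerz and Saito. For any $n$, that term vanishes in the limit over finite extensions of $\F$, because $\sH^{d+1}=0$ on $\ov X$. This proves (c).\qed

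\subsection{Complements}

\begin{cor}\label{finite}
Under \textup{(T)}, the groups $CH_1(V,j;\Z/l^n)$ are finite for every $\F$-variety $V$ and all $j$ and $n$.
\end{cor}

\begin{proof}
Use induction on $\dim V$. By localization, the assertion for $V$ is then equivalent to the assertion for any dense open subset. Gabber's theorem and transfer reduce it to the smooth projective case, which follows from Theorem \ref{main}(a).
\end{proof}

\begin{rema}
The conjectures of Beilinson and Parshin predict that the kernels in (iii) are zero. We do not prove this. The theorem shows that, under (T), such a kernel vanishes as soon as $CH_1(X,j)$ is finitely generated. Without any finite generation hypothesis, it identifies the $l$-primary torsion of $CH_1(X,j)$ with the finite group $H^{2d-2-j}(X,\Z_l(d-1))_{\mathrm{tors}}$.
\end{rema}

\section{Zero-cycles over global fields of positive characteristic}\label{global}

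Let $C$ be a smooth, projective, geometrically connected curve over $\F$. Let $k=\F(C)$, and let $k_v$ be its completion at a closed point $v$.

\begin{theo}
Assume \textup{(T)}.
\begin{itemize}
\item[(a)] For every $k$-variety $V$, the groups $CH_0(V)/l^n$ are finite.
\end{itemize}
Suppose moreover that $V$ is smooth and geometrically integral, and is the generic fibre of a morphism $X\to C$, with $X$ smooth, projective and connected of dimension $d$.
\begin{itemize}
\item[(b)] Let $z_v\in CH_0(V_{k_v})$ be a family orthogonal to the $l$-primary Brauer group of $V$. For every $n$, there is a zero-cycle on $V$ having the same class as $z_v$ in $H^{2d-2}(V_{k_v},\mu_{l^n}^{\otimes d-1})$ for all $v$.
\item[(c)] If $d\ge3$, the map
$$H^d_\nr(V,\Q_l/\Z_l(d-1))\to\prod_vH^d_\nr(V_{k_v},\Q_l/\Z_l(d-1))$$
is injective.
\end{itemize}
\end{theo}

\begin{proof}
The group $CH_0(V)$ is a quotient of the group of one-cycle classes on a model of $V$. So (a) follows from Corollary \ref{finite}.

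By a theorem of Saito and Colliot-Th\'el\`ene \cite[Th.~7.3]{CTK}, statement (b) holds whenever $K_2(X)=0$.

For (c) we argue as in \cite[Prop.~8.11]{CTK}. A class in the kernel has no residue along the horizontal divisors of $X$. Its residues along the components of the fibre over $v$ can be computed after base change to $\hat\sO_{C,v}$, so they vanish too. The class therefore lies in $H^d_\nr(X,\Q_l/\Z_l(d-1))$, which is zero by Theorem \ref{main}(b).
\end{proof}

For $d=3$, part (b) is the conclusion of \cite[Th.~7.4]{CTK}. Part (c) extends to all dimensions, under (T) and away from $p$, the statement asked for surfaces over $k$ in \cite[Question 8.8]{CTK}.

\end{document}
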